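# Kobayashi metrics along a skeleton

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth projective variety over a sufficiently large non-archimedean field of residue characteristic zero. We prove that, on a dense open subset of $X$, the points at Kobayashi distance zero from a given point form exactly its fibre in the maximal rationally connected fibration. In particular $X$ is generically hyperbolic as soon as it is not uniruled. The proof compares the Kobayashi metric with Temkin's Kähler norm at points lying over a skeleton. In every residue characteristic, we show that $X$ is measure hyperbolic if and only if it is not uniruled.

## 1. Introduction

### 1.1. The general context: hyperbolicity in Berkovich geometry

Throughout, a *field* $F$, $K$ or $L$ is algebraically closed, of characteristic zero, and complete for a non-trivial non-archimedean absolute value. Let $X$ be a smooth connected projective variety over $K$, and let $\mathbf D$ be the closed unit disc. Cherry [Ch2] introduced the semi-distance
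$$d_X(a,b)=\inf\sum_j|z_j-w_j|\qquad(a,b\in X(K)).$$
The infimum runs over all finite chains of morphisms $\psi_j:\mathbf D\to X^{\rm an}$ and points $z_j,w_j\in\mathbf D(K)$ with $\psi_j(w_j)=\psi_{j+1}(z_{j+1})$ that start at $a$ and end at $b$. It is $+\infty$ if there is no chain.

This semi-distance vanishes along every *entire curve*, that is, every non-constant morphism $\mathbf A^{1,\rm an}\to X^{\rm an}$. Cherry asked whether degeneracy of $d_X$, or the existence of an entire curve, always forces the existence of a rational curve.

Several special classes are understood:

- curves [Ber, Ch2, RV];
- abelian varieties, and varieties controlled by their Albanese map [Ch1, Ch2, ACW];
- varieties with suitable symmetric differentials [CR];
- varieties with a hyperbolic reduction [JV].

For complex varieties, Campana [Ca2] conjectured a description in full generality: at a general point, the Kobayashi pseudo-distance should collapse exactly the fibres of a canonical fibration, the core. We solve the corresponding non-archimedean problem in residue characteristic zero. The fibration that appears is a different one.

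### 1.2. Our main result

Let $\pi:X_0\to Z_0$ be the maximal rationally connected fibration of $X$, where $X_0\subseteq X$ is a dense Zariski-open subset (see 2.4). The set $X(K)$ carries the topology induced by the absolute value.

**Main Theorem (global setting).** *Assume that the residue field of $K$ has characteristic zero and infinite transcendence degree over $\mathbf Q$. There is a subset $\Omega\subseteq X_0(K)$, open and dense in $X(K)$, such that for all $a\in\Omega$ and $b\in X(K)$,*
$$d_X(a,b)=0\iff b\in\pi^{-1}(\pi(a)).$$
*In particular:*

1. *$d_X$ vanishes identically if and only if $X$ is rationally connected.*
2. *If $X$ is not uniruled, then $d_X$ separates each point of $\Omega$ from all other points, and the union of the entire curves of $X$ is nowhere dense in $X(K)$.*

This applies, for instance, to the completed algebraic closure of $\mathbf C((t))$. It says that a variety covered by entire curves is covered by rational curves, which is false over $\mathbf C$. No assumption is made on the reduction of $X$, and the abundance conjecture is not used.

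The result has two limits. It answers the generic form of Cherry's question only, and says nothing about entire curves avoiding $\Omega$. In positive residue characteristic we obtain only its counterpart for volumes (Theorem 7.1), and we do not know whether the statement above holds.

### 1.3. About our proof

The points of $\Omega$ come from skeleta in the sense of Ducros, Hrushovski, Loeser and Ye [DHLY]. Suppose that $X$ has dimension $n$ and is defined over a subfield $F\subseteq K$. Call $x\in X^{\rm an}_F$ *skeletal* if it belongs to $u^{-1}(S_n)$ for some rational map $u=(u_1,\dots,u_n):X\dashrightarrow\mathbf G_{\rm m}^n$, where $S_n$ is the standard skeleton of the torus.

For $a\in X(K)$ lying over such a point and $v\in T_aX$, set
$$\|v\|_x=\max_i|d\log u_i(v)|.$$
Let $k_X$ be the infinitesimal form of $d_X$ (see 2.2).

**Main Theorem (skeleton setting).** *Assume that the residue characteristic is zero and that $X$ is not uniruled. Let $x\in X_F^{\rm an}$ be skeletal.*

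1. *There is $c(x)>0$ such that, for every extension $K$ of $F$, every $a\in X(K)$ over $x$ and every $v\in T_aX$,*
$$c(x)\,\|v\|_x\leqslant k_X(v)\leqslant\|v\|_x .$$
2. *If $x$ maximizes the Kähler seminorm of a non-zero pluricanonical form, then $k_X(v)=\|v\|_x$.*

The loci in (2) are the skeleta of Kontsevich–Soibelman and Mustaţă–Nicaise, in the form given by Temkin [Te]. The Kobayashi metric is thus computed exactly along them.

The argument has four steps.

**Step 1.** We prove a Schwarz lemma for Jacobians of polydiscs (Proposition 3.1). Its complex model [KO] needs a big canonical class. Here pseudo-effectivity is enough, because differentiation does not increase the Gauss norm. That fact is also the basis of [CR].

**Step 2.** The Schwarz lemma is useful only where a certain sequence of sections is not too small. An inequality of Izumi and Bernstein–Walsh type shows that this holds at skeletal points (Corollary 4.2).

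**Step 3.** This is the main point. Every disc through a point over a skeleton, however transcendental, moves in an analytic family whose transverse size does not depend on the disc (Proposition 5.2). The family is obtained by differentiating the coefficients of the disc, as in Dwork's construction of the generic disc (see [Ke]). The bound for volumes then becomes a bound for lengths.

**Step 4.** We integrate this bound and apply it to the base of $\pi$. The passage from derivatives to distances is close to the Royden-type criterion of [RV].

## 2. Preliminaries

### 2.1. Polydiscs

We write $K\{z\}$ for the Tate algebra of $\mathbf D^r$ and $\eta$ for its Gauss point. For $h\in K\{z\}$,
$$|h(0)|\leqslant|h(\eta)|,\qquad |(\partial_ih)(\eta)|\leqslant|h(\eta)|.\tag{a}$$

Fix an embedding $X\subseteq\mathbf P^N$. Since $K\{z\}$ is factorial, a morphism $\mathbf D^r\to X^{\rm an}$ is given by a tuple $(f_0,\dots,f_N)$ in $K\{z\}$ that satisfies the equations of $X$ and generates the unit ideal.

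More generally, a *meromorphic polydisc centred at $a$* is a tuple without common factor that satisfies the equations of $X$ and whose value at $0$ is a non-zero vector representing $a$.

### 2.2. Invariant metrics

Let $a\in X(K)$, $v\in T_aX$ and $\xi\in\bigwedge^nT_aX$. Define
$$k_X(v)=\inf\{|\lambda|:\ \psi:\mathbf D\to X^{\rm an},\ \psi(0)=a,\ \lambda\psi'(0)=v\},$$
$$e_X(\xi)=\inf\{|\lambda|:\ \psi:\mathbf D^n\to X^{\rm an},\ \psi(0)=a,\ \lambda\,{\rm Jac}_0\psi=\xi\},$$
where ${\rm Jac}_0\psi=\partial_1\psi(0)\wedge\dots\wedge\partial_n\psi(0)$. We say that $X$ is *measure hyperbolic* if $e_X$ is non-zero at a dense set of points of $X(K)$.

### 2.3. Skeletal points

Let $X$ be defined over $F$. Saying that $x\in u^{-1}(S_n)$ means that the $u_i$ are invertible at $x$ and that
$$\Big|\sum c_Iu^I(x)\Big|=\max_I|c_I|\,|u^I(x)|\qquad(c_I\in F).\tag{b}$$
Then $x$ is Zariski-generic, and $u$ is étale at every $a\in X(K)$ over $x$. We denote by $v_1,\dots,v_n$ the basis of $T_aX$ dual to the $d\log u_i$.

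**Lemma 2.1.** *The fibre of $X_K^{\rm an}\to X_F^{\rm an}$ over a skeletal point $x$ is a neighbourhood of each of its $K$-points $a$.*

*Proof.* The set $u^{-1}(u(x))$ is finite. Choose a neighbourhood $\mathcal V$ of $x$ on which $u$ is defined and which contains no other point of this set.

Let $y\in X_K^{\rm an}$ lie over $\mathcal V$ and satisfy $|u_i(y)-u_i(a)|<|u_i(a)|$ for all $i$. By (b), $|G(u(y))-G(u(a))|<|G(u(a))|$ for every non-zero polynomial $G$ over $F$. So the image of $y$ belongs to $u^{-1}(u(x))\cap\mathcal V=\{x\}$. ∎

### 2.4. Input from birational geometry

We use two theorems. Both hold over any algebraically closed field of characteristic zero.

**(B1)** [BDPP, Corollary 0.3] If $X$ is not uniruled, its canonical bundle $\omega$ is pseudo-effective. Hence, for $A$ ample, there are integers $0\leqslant q_j\leqslant m_j$ with $m_j>0$ and $q_j/m_j\to0$, and non-zero sections $s_j\in H^0(X,\omega^{m_j}\otimes A^{q_j})$.

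**(B2)** [Ca1, KMM, GHS] There are a smooth projective variety $Z$ which is not uniruled, dense Zariski-open subsets $X_0\subseteq X$ and $Z_0\subseteq Z$, and a smooth proper surjective morphism $\pi:X_0\to Z_0$ with the following property. Any two points of a fibre are joined by a chain of rational curves in that fibre. The variety $Z$ is a point if and only if $X$ is rationally connected. If $X$ is not uniruled, we take $Z=X$ and $\pi={\rm id}$.

## 3. A Schwarz lemma for pseudo-effective canonical classes

In Sections 3 and 4, the variety $X\subseteq\mathbf P^N$ is defined over $F$, has dimension $n\geqslant1$ and is not uniruled. The residue characteristic is arbitrary.

Let $A=\mathcal O(1)$, with coordinate sections $x_0,\dots,x_N$. For $I=(i_0<\dots<i_n)$, set
$$w_I=x_{i_0}^{n+1}\,d(x_{i_1}/x_{i_0})\wedge\dots\wedge d(x_{i_n}/x_{i_0}).$$
These are global sections of $\omega\otimes A^{n+1}$, and they generate it because $X$ is smooth.

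Metrize $A$ and $\omega\otimes A^{n+1}$ by the conditions $\max_i\|x_i\|=1$ and $\max_I\|w_I\|=1$. This gives continuous metrics on all the bundles $\omega^m\otimes A^q$, and on $\bigwedge^nTX=\omega^{-1}$.

Fix sections $s_j$ as in (B1), scaled so that $\sup\|s_j\|=1$. Set
$$\theta(y)=\limsup_j\|s_j(y)\|^{1/m_j}\in[0,1]\qquad(y\in X_F^{\rm an}).$$
We also write $\theta$ for the pull-back of this function to $X_K^{\rm an}$.

**Proposition 3.1.** *Let $K$ be an extension of $F$, and let $\psi$ be a meromorphic polydisc of dimension $n$ centred at $a\in X(K)$. Then*
$$\theta(a)\,\|{\rm Jac}_0\psi\|\leqslant1 .$$

*Proof.* Write $\psi=(f_0,\dots,f_N)$. Let $W_I$ be the determinant with rows $f_I,\partial_1f_I,\dots,\partial_nf_I$, where $f_I=(f_i)_{i\in I}$. Then
$$\psi^*(w_I/x_i^{n+1})=(W_I/f_i^{n+1})\,dz.$$
Put $M=\max_i|f_i|$. Wherever $M\neq0$, the norm of the Jacobian of $\psi$ is therefore
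$$J=\max_I|W_I|/M^{n+1}.$$
By (a), $J(\eta)\leqslant1$.

Let $s\in H^0(X,\omega^m\otimes A^q)$. Away from the common zeros of the $f_i$, the tuple trivializes $\psi^*A$, and we can write $\psi^*s=h\,(dz)^m$. The function $h$ is regular on $\operatorname{Spec}K\{z\}$ outside a closed subset of codimension at least two. Hence $h\in K\{z\}$. Wherever $M\neq0$,
$$|h|=(\|s\|\circ\psi)\,J^mM^q .$$

Applying $|h(0)|\leqslant|h(\eta)|$ to $s=s_j$ gives
$$\|s_j(a)\|^{1/m_j}J(0)\leqslant\big(M(\eta)/M(0)\big)^{q_j/m_j}.$$
The right-hand side tends to $1$. ∎

## 4. Lower bounds for sections

**Lemma 4.1.** *Let $K$ be an extension of $F$, and let $\mathcal U\subseteq X_K^{\rm an}$ be a neighbourhood of a point $a\in X(K)$. There is $C\geqslant1$ such that*
$$\sup\|s\|\leqslant C^m\sup_{\mathcal U}\|s\|$$
*for all $0\leqslant q\leqslant m$ and all $s\in H^0(X,\omega^m\otimes A^q)$.*

*Proof.* The space $X_F^{\rm an}$ is covered by the affinoid domains $\{\|x_i\|=\|w_I\|=1\}$. On each of them, our line bundles are isometrically trivial. So $\sup\|s\|$ is attained on the union of their Shilov boundaries, a finite set independent of $s$.

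Enlarge $K$, replacing $\mathcal U$ by its preimage, so that each point of this finite set lies under a point of $X(K)$. It is then enough to bound $\|s(b)\|$ for a fixed $b\in X(K)$, and we may assume $b\neq a$.

Let $\Gamma$ be the normalization of an irreducible curve in $X_K$ through $a$ and $b$. Let $a',b'\in\Gamma(K)$ lie over these points. On the affine curve $\Gamma\setminus\{a'\}$, choose:

- sections $\tau_1$ and $\tau_2$ of the pull-backs of $\omega^{-1}$ and $A^{-1}$, not vanishing at $b'$;
- a non-constant regular function $g$.

The map $g:\Gamma\setminus\{a'\}\to\mathbf A^1$ is finite. For $R\in|K^\times|$ large, the affinoid $\{|g|\leqslant R\}$ contains $b'$. Its Shilov boundary lies in the compact set $\{|g|=R\}$, which for large $R$ is mapped into $\mathcal U$.

The maximum principle, applied to the function $s\tau_1^m\tau_2^q$, gives
$$\|s(b)\|\,\|\tau_1(b')\|^m\|\tau_2(b')\|^q\leqslant\sup_{\mathcal U}\|s\|\cdot\sup_{|g|=R}\|\tau_1\|^m\|\tau_2\|^q .$$
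Since $q\leqslant m$, this is the required bound. ∎

**Corollary 4.2.** *If $x$ is skeletal, then $\theta(x)>0$.*

*Proof.* Choose $K$ and $a\in X(K)$ over $x$. By Lemma 2.1, we may apply Lemma 4.1 with $\mathcal U$ the fibre over $x$. This gives $\|s_j(x)\|\geqslant C^{-m_j}$. ∎

## 5. Discs through a point over a skeleton

In this section the residue characteristic is zero. Let $x\in u^{-1}(S_n)$ be a skeletal point of $X_F^{\rm an}$, and let $a\in X(K)$ lie over it.

**Lemma 5.1.** *There are an extension $L$ of $K$ and commuting $F$-derivations $\delta_1,\dots,\delta_n$ of $L$ such that*
$$|\delta_ic|\leqslant|c|\quad(c\in L),\qquad \delta_i(u_i(a))=u_i(a),\qquad \delta_i(u_j(a))=0\quad(j\neq i).$$

*Proof.* Write ${\rm val}=-\log|\cdot|$. The statement is unaffected by rescaling the $u_i$ by elements of $F^\times$, and by monomial changes in ${\rm GL}_n(\mathbf Z)$. As ${\rm val}\,F^\times$ is divisible, (b) allows us to assume the following, for some $r$:

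- the numbers $\gamma_i={\rm val}\,u_i(a)$, $i\leqslant r$, are $\mathbf Q$-linearly independent modulo ${\rm val}\,F^\times$;
- the $u_i(a)$, $i>r$, are units whose residues $\tilde u_i$ are algebraically independent over $\tilde F$.

Let $L=\tilde K((t^{\mathbf R}))$ be the field of Hahn series. It is algebraically closed and spherically complete.

*Embedding $K$ in $L$.* By [Ka], $F$ embeds isometrically in $\tilde F((t^{{\rm val}F^\times}))\subseteq L$.

Complete the $u_i(a)$ to a family in $K$ made of two kinds of elements. The first kind have valuations forming a $\mathbf Q$-basis of ${\rm val}\,K^\times/{\rm val}\,F^\times$. The second kind are units whose residues form a transcendence basis of $\tilde K/\tilde F$.

Send an element $c$ of the first kind to $t^{{\rm val}\,c}$, and one of the second kind to $\tilde c$. The field generated over $F$ by the family carries the Gauss absolute value, so this is an isometric embedding. It extends to the algebraic closure $K_1$ of that field in $K$.

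The extension $K/K_1$ is immediate, and the embedding extends to $K$ by Zorn's lemma. Indeed, suppose it is defined on an algebraically closed intermediate field $K_2$, and let $c\in K\setminus K_2$. The nested discs $\{|T-b|\leqslant|c-b|\}$, $b\in K_2$, have a common point $c'$ in $L$. The infimum of the $|c-b|$ is not attained, so $|c'-b|=|c-b|$ for all $b$. Thus $c\mapsto c'$ is isometric on $K_2(c)$, and extends to its algebraic closure.

*The derivations.* For $i\leqslant r$, choose a $\mathbf Q$-linear map $\ell_i:\mathbf R\to\mathbf Q$ that kills ${\rm val}\,F^\times$ and the $\gamma_j$ with $j\neq i$, and sends $\gamma_i$ to $1$. Set
$$\delta_i\Big(\sum c_\gamma t^\gamma\Big)=\sum\ell_i(\gamma)c_\gamma t^\gamma .$$
For $i>r$, let $\delta_i$ act on each coefficient by the derivation $\tilde u_i\,\partial/\partial\tilde u_i$ of $\tilde K/\tilde F$, taken with respect to the chosen transcendence basis. These derivations have the required properties. ∎

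For $g\in F(X)^\times$ we have $dg(v_i)=\delta_i(g(a))$, and so $|d\log g(v_i)|\leqslant1$. Hence
$$\|v\|_x=\max_{g\in F(X)^\times}|d\log g(v)|.$$
In particular this norm does not depend on $u$.

**Proposition 5.2.** *Let $\varpi\in F$ with $0<|\varpi|<1$. For every $\psi:\mathbf D\to X_K^{\rm an}$ with $\psi(0)=a$, there is a morphism $\Psi:\mathbf D\times\mathbf D^n\to X_L^{\rm an}$, in variables $(z,S)$, such that*
$$\Psi(z,0)=\psi(z),\qquad\frac{\partial\Psi}{\partial S_i}(0,0)=\varpi v_i .$$
*If $\psi$ is constant, $\Psi$ can be taken to be defined over $K$.*

*Proof.* For $c\in L$, put
$$\sigma(c)=\sum_{\alpha\in\mathbf N^n}\frac{\delta^\alpha c}{\alpha!}\,(\varpi S)^\alpha .$$
Since $|\alpha!|=1$, this series lies in $L\{S\}$ and has Gauss norm at most $|c|$. By the Leibniz rule, $\sigma$ is a homomorphism of $F$-algebras. Acting on coefficients, it extends to a homomorphism $L\{z\}\to L\{z,S\}$.

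Write $\psi=(f_0,\dots,f_N)$. The $\sigma(f_i)$ generate the unit ideal. They also satisfy the equations of $X$, since these have coefficients in $F$. So they define a morphism $\Psi$, and $\Psi(z,0)=\psi(z)$.

Moreover,
$$u_j(\Psi(0,S))=\sigma(u_j(a))=u_j(a)\exp(\varpi S_j),$$
which gives the partial derivatives.

Finally, the $\delta_i$ preserve the field generated over $F$ by the affine coordinates of $a$, because it is algebraic over $F(u(a))$. If $\psi$ is constant, take the $f_i$ in that field. ∎

**Theorem 5.3.** *Assume that $X$ is not uniruled. Then*
$$c(x)\|v\|_x\leqslant k_X(v)\leqslant\|v\|_x\qquad(v\in T_aX),$$
*where*
$$c(x)=\theta(x)\,\|(d\log u_1\wedge\dots\wedge d\log u_n)(x)\|^{-1}>0.$$
*If $x$ maximizes the Kähler seminorm of a non-zero $\beta\in H^0(X,\omega^m)$ with $m>0$, then $k_X(v)=\|v\|_x$.*

*Proof.* The constant $c(x)$ is positive by Corollary 4.2.

*Upper bound.* Proposition 5.2, applied to the constant disc, gives a polydisc over $K$ centred at $a$ with partial derivatives $\varpi v_i$. Restricting it to lines gives $k_X(v)\leqslant\|v\|_x/|\varpi|$. Let $|\varpi|$ tend to $1$.

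*Lower bound.* Let $\psi$ be a disc centred at $a$, and write $\psi'(0)=\sum\lambda_iv_i$. We may assume $|\lambda_1|=\|\psi'(0)\|_x$. Take $\Psi$ as in Proposition 5.2, and let $\Phi$ be its restriction to $\{S_1=0\}$. This is a polydisc of dimension $n$ centred at $a$, and
$${\rm Jac}_0\Phi=\lambda_1\varpi^{n-1}\,v_1\wedge\dots\wedge v_n .$$
Proposition 3.1 over $L$ gives $c(x)|\lambda_1||\varpi|^{n-1}\leqslant1$. Letting $|\varpi|$ tend to $1$, we get
$$\|\psi'(0)\|_x\leqslant c(x)^{-1}.\tag{c}$$
This is the lower bound.

*Equality.* The Kähler seminorm $\|\cdot\|_\Omega$ of [Te] is the largest seminorm on differentials with $\|dg\|_\Omega\leqslant|g|$. It is extended to exterior and tensor powers.

Write $\Phi^*\beta=h\,(dz\wedge dS_2\wedge\dots\wedge dS_n)^m$, and let $y\in X_F^{\rm an}$ be the image of the Gauss point. By (a), the partial derivatives are non-expansive at that point. Hence $|h(\eta)|\leqslant\|\beta(y)\|_\Omega$.

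Write also $\beta=g\,(d\log u_1\wedge\dots\wedge d\log u_n)^m$. Then $g(x)\neq0$ and $\|\beta(x)\|_\Omega\leqslant|g(x)|$. Therefore
$$|\lambda_1\varpi^{n-1}|^m\,|g(x)|=|h(0)|\leqslant\|\beta(y)\|_\Omega\leqslant\|\beta(x)\|_\Omega\leqslant|g(x)| .$$
So (c) holds with $1$ in place of $c(x)$. ∎

This proves the Main Theorem in the skeleton setting.

## 6. The main theorem

The residue characteristic is still zero. We first integrate the bound (c).

**Lemma 6.1.** *Let $Z$ be a smooth projective variety over $F$, of dimension $r\geqslant1$ and not uniruled. Let $b\in Z(K)$ lie over a skeletal point $x$. Then $b$ has arbitrarily small neighbourhoods $P\simeq\mathbf D^r$, with coordinates $y_1,\dots,y_r$, for which there is a constant $C\geqslant1$ with the following property.*

*If $\psi:\mathbf D\to Z_K^{\rm an}$ and $z_0,z_1\in\mathbf D(K)$ satisfy $\psi(z_0)\in P$ and $|z_1-z_0|<1/C$, then $\psi(z_1)\in P$ and*
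$$\max_i|y_i(\psi(z_1))-y_i(\psi(z_0))|\leqslant C|z_1-z_0| .$$

*Proof.* Let $x\in u^{-1}(S_r)$. The functions $u_i/u_i(b)-1$ identify an open neighbourhood of $b$ with an open polydisc. By Lemma 2.1, we may assume that this neighbourhood lies over $x$.

Let $P$ be a smaller closed polydisc around $b$, of radius $|\rho|$ with $\rho\in K^\times$. Put $y_i=(u_i/u_i(b)-1)/\rho$. The residue classes of the $K$-points of $P$ are open in $Z_K^{\rm an}$.

Let $W=\psi^{-1}(P)$, a strictly affinoid domain of $\mathbf D$, and let $g_i=y_i\circ\psi$ on $W$. Every point of $\mathbf D(K)$ is a centre of $\mathbf D$. So (c) gives $|g_i'|\leqslant C$ on $W(K)$, and hence on $W$, where
$$C=\max\big(1,(c(x)|\rho|)^{-1}\big).$$

We claim that the open disc $\Delta=\{|z-z_0|<1/C\}$ is contained in $W$. Otherwise, since $\Delta$ is connected and $W$ is closed, $\Delta$ contains a point $\zeta\in W$ that is not interior to $W$.

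If the residues of all the $g_i(\zeta)$ were in $\tilde K$, then $\psi(\zeta)$ would lie in an open residue class of $P$, and $\zeta$ would be interior. So some $g_i(\zeta)$ has transcendental residue.

Thus $\zeta$ is the Gauss point of a disc of radius $R<1/C$ with $R\in|K^\times|$, and $g_i$ reduces there to a non-constant rational function. The derivative of that function is non-zero, because $\tilde K$ has characteristic zero. Hence $|g_i'(\zeta)|=1/R>C$, a contradiction.

Now $g_i$ is a power series on $\Delta$, bounded by $1$. Its $k$-th coefficient at $z_0$ is therefore at most $C^k$ in absolute value. The inequality follows. ∎

Let $X$ be smooth, connected and projective over $K$, and let $\pi:X_0\to Z_0\subseteq Z$ be as in (B2).

Define $\Omega$ as the set of $a\in X_0(K)$ such that $\pi(a)$ lies over a skeletal point of some model of $Z$ over some subfield $F\subseteq K$. The subfield may depend on $a$. If $Z$ is a point, set $\Omega=X(K)$.

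**Theorem 6.2.** *The set $\Omega$ is open. For $a\in\Omega$ and $b\in X(K)$, one has $d_X(a,b)=0$ if and only if $b\in\pi^{-1}(\pi(a))$. If $\tilde K$ has infinite transcendence degree over $\mathbf Q$, then $\Omega$ is dense in $X(K)$.*

*Proof.* Openness follows from Lemma 2.1. Two points of a fibre of $\pi$ are at distance zero, since $d_{\mathbf P^1}=0$. So we may assume $r=\dim Z\geqslant1$.

*Separation.* Let $a\in\Omega$. Take $P\subseteq Z_0^{\rm an}$ and $C$ as in Lemma 6.1, around $\pi(a)$.

Let $X'\subseteq X\times Z$ be the closure of the graph of $\pi$. Since $\pi$ is proper, the part of $X'$ lying over $Z_0$ is the graph itself.

Consider a disc $\psi:\mathbf D\to X^{\rm an}$ that meets $X_0$. As $K\{z\}$ is a principal ideal domain, $\pi\circ\psi$ extends to a morphism $\bar\psi:\mathbf D\to Z^{\rm an}$. The pair $(\psi,\bar\psi)$ takes values in $X'$. So whenever $\bar\psi(z)\in P$, we have $\psi(z)\in X_0$ and $\pi(\psi(z))=\bar\psi(z)$.

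Now take a chain of discs from $a$ to $b$ of total length $\ell<1/C$. Apply Lemma 6.1 to its discs in turn. All the junction points lie in $\pi^{-1}(P)$, as does $b$, and
$$\max_i|y_i(\pi(b))-y_i(\pi(a))|\leqslant C\ell .$$
If $d_X(a,b)=0$, we may let $\ell$ tend to $0$, and $\pi(b)=\pi(a)$.

*Density.* The set $X_0(K)$ is dense in $X(K)$, and the smooth map $\pi$ is open on $K$-points. So it is enough to work in $Z$.

Let $b_0\in Z(K)$, and let $t_1,\dots,t_r$ be rational functions forming local coordinates at $b_0$. Choose a finitely generated, non-trivially valued subfield of $K$ over which $Z$, $b_0$ and the $t_i$ are defined. Let $F$ be the completion of its algebraic closure. Then $\tilde F$ has finite transcendence degree over $\mathbf Q$.

So there are units $\lambda_1,\dots,\lambda_r\in K$ whose residues are algebraically independent over $\tilde F$. For small $\rho\in F^\times$, there is a point near $b_0$ with $t_i=\rho\lambda_i$. It satisfies (b) with $u_i=t_i$, so it lies over a skeletal point. These points tend to $b_0$ as $\rho$ tends to $0$. ∎

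The two consequences listed in the Main Theorem follow. For (1), if $Z$ is not a point, a point of $\Omega$ is at positive distance from every point outside its fibre. For (2), all the $K$-points of an entire curve are at distance zero from each other. So when $\pi={\rm id}$, no entire curve meets the dense open set $\Omega$.

**Remark 6.3.** One cannot replace $\mathbf A^1$ by $\mathbf G_{\rm m}$ in (2), as the uniformization of a Tate curve shows.

## 7. Applications to volumes, in any residue characteristic

Here $K$ has arbitrary residue characteristic, for instance $K=\mathbf C_p$. There may then be no $K$-point over a skeleton, and we replace Corollary 4.2 by an averaging argument.

**Theorem 7.1.** *A smooth connected projective variety $X$ over $K$, of dimension $n\geqslant1$, is measure hyperbolic if and only if it is not uniruled. If it is uniruled, $e_X$ vanishes on a dense Zariski-open subset.*

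*Proof.* Suppose that $X$ is uniruled. There is a dominant morphism $\mathbf A^1\times Y\to X$ with $Y$ smooth of dimension $n-1$, and it is étale on a dense open subset. Around a point of that subset, restrict it to the product of a disc of radius $R$ with a fixed polydisc in $Y$. Letting $R$ tend to infinity shows that $e_X$ vanishes at the image point.

Suppose now that $X$ is not uniruled, and use Sections 3 and 4 with $F=K$. By Proposition 3.1, $e_X(\xi)\geqslant\theta(a)\|\xi\|$ for $\xi\in\bigwedge^nT_aX$. So it is enough to find, in a given non-empty open subset of $X(K)$, a point with $\theta>0$. Below, $C$ denotes constants independent of $j$.

*Reduction to polynomials.* Choose a non-zero $\tau\in H^0(X,\omega^{-1}\otimes A^l)$ for some $l>0$. Choose also a finite linear projection
$$p=(\ell_0:\dots:\ell_n):X\to\mathbf P^n,$$
of degree $D$.

There is a closed polydisc $Q\subseteq\mathbf A^{n,\rm an}$ whose preimage is a disjoint union of copies $P_1,\dots,P_D$ of $Q$. We may choose it so that $\tau$ has no zero on the $P_i$ and $P_1(K)$ lies in the given open set. Identify $Q$ with $\mathbf D^n$ by an affine change of coordinates.

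Put $d_j=q_j+lm_j$. The norm
$$G_j={\rm Nm}_p\big(s_j\tau^{m_j}/\ell_0^{d_j}\big)$$
is a polynomial of degree at most $Dd_j\leqslant Cm_j$.

On each $P_i$, the absolute value of $s_j\tau^{m_j}/\ell_0^{d_j}$ agrees with $\|s_j\|$ up to a factor between $C^{-m_j}$ and $C^{m_j}$. Lemma 4.1 and the multiplicativity of the Gauss norm give
$$|G_j(\eta)|\geqslant C^{-m_j}.\tag{d}$$
Since $\|s_j\|\leqslant1$ on the other sheets, we also have
$$\|s_j(a)\|\geqslant C^{-m_j}|G_j(p(a))|\qquad(a\in P_1(K)).\tag{e}$$

*Averaging.* Fix $\varpi\in K$ with $0<|\varpi|<1$. Let $\mu$ be the law of $\sum_{k\geqslant0}\varepsilon_k\varpi^k$, where the $\varepsilon_k$ are independent and uniform in $\{0,1\}$.

A closed disc of radius $|\varpi|^k$ has $\mu$-mass at most $2^{-k}$. With $\gamma=-2\log|\varpi|$, it follows that
$$\int\log|z-\alpha|\,d\mu(z)\geqslant\log\max(1,|\alpha|)-\gamma\qquad(\alpha\in K).$$
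By factorization, a non-zero polynomial $G$ in one variable satisfies $\int\log|G|\,d\mu\geqslant\log|G(\eta)|-\gamma\deg G$.

In $n$ variables, integrate over the last variable, and continue with a coefficient of maximal Gauss norm. This gives
$$\int\log|G|\,d\mu^{\otimes n}\geqslant\log|G(\eta)|-n\gamma\deg G .$$

Transport $\mu^{\otimes n}$ to $P_1(K)$. By (d) and (e), the non-negative functions $-m_j^{-1}\log\|s_j\|$ have bounded integrals. By Fatou's lemma, their lower limit $-\log\theta$ is finite almost everywhere. ∎

**Corollary 7.2.** *Let $X$ be as in Theorem 7.1.*

1. *If some morphism $\mathbf A^{1,\rm an}\times\mathbf D^{n-1}\to X^{\rm an}$ is étale at one point, then $X$ is uniruled.*
2. *If some morphism $f:\mathbf A^{N,\rm an}\to X^{\rm an}$ is smooth at one point, then $X$ is rationally connected.*

*Proof.* In case (1), the first paragraph of the previous proof shows that $e_X$ vanishes on a non-empty open subset of $X(K)$. So $X$ is not measure hyperbolic.

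In case (2), suppose that the variety $Z$ of (B2) has dimension $r\geqslant1$. There is an affine subspace $\mathbf A^r\subseteq\mathbf A^N$ on which $\pi\circ f$ is defined and étale at some $K$-point. By the previous proof, the function $\theta$ of $Z$ is positive on a dense subset of $Z(K)$. So we can choose the point so that $\theta$ is positive at its image.

Restrict $\pi\circ f$ to the polydisc of radius $R\in|K^\times|$ around that point, and rescale to $\mathbf D^r$. After removing common factors, this is a meromorphic polydisc in $Z$. The norm of its Jacobian at the centre is a positive constant times $R^r$. For large $R$, this contradicts Proposition 3.1. ∎
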